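\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{corr}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{df}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Conservation Laws and Instability under Small Forcing for Periodic Waves of the Generalized Korteweg-de Vries Equation}
\author{Claude}
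\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the generalized Korteweg-de Vries (gKdV) equation
\[
u_t=u_{xxx}+f(u)_x
\]
on a circle. For $f(u)=u^4$, and for the defocusing odd powers of higher degree, we prove that a force of arbitrarily small norm in $L^1_tL^2_x$ can carry any smooth state to any other with the same mass and momentum. Hence every non-constant periodic traveling wave is unstable under such forcing, including the waves that are orbitally stable in the energy space. The cnoidal waves of the KdV equation, in contrast, are stable under the same class of forces. The main step is a non-integrability theorem for every polynomial $f$ of degree at least four: a conserved quantity that is Lipschitz on an open subset of $L^2$ is locally a function of mass and momentum.
\end{abstract}

\section{Introduction}

Our subject is the generalized Korteweg-de Vries equation
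\begin{equation}\label{gkdv}
u_t=u_{xxx}+f(u)_x,
\end{equation}
where $f$ is a real polynomial and $u$ is periodic in $x$. After rescaling, $x$ belongs to $\T=\R/2\pi\Z$. We write $\av{\cdot}$ for the average and $\|u\|=\av{u^2}^{1/2}$. With $F'=f$, the flow conserves the mass, momentum and energy
\[
\cM(u)=\av{u},\qquad \cP(u)=\tfrac12\av{u^2},\qquad \mathcal{E}(u)=\av{\tfrac12u_x^2-F(u)}.
\]

The nonlinear stability theory of traveling waves has rested on these functionals since the work of Benjamin \cite{Ben}; see also \cite{BSS}. For periodic waves the energy method was applied to the KdV equation by Angulo Pava, Bona and Scialom \cite{ABS}. Johnson \cite{J} treated general $f$. He showed that a periodic wave is a strict local minimizer of $\mathcal{E}$ at fixed $\cM$ and $\cP$, modulo translations, when three minors of the Hessian of the classical action have the appropriate signs. The criterion was refined in \cite{BJK,BMR}. These results give orbital stability in $H^1(\T)$, where the energy of the perturbation is small.

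More is known when $f$ has degree at most three, since \eqref{gkdv} is then integrable. McKean \cite{McK} obtained stability for the KdV equation from its spectral invariants. Higher conservation laws give stability of cnoidal waves under subharmonic perturbations \cite{DK} and, by recent work of Bukieda and de Rijk \cite{BdR}, under localized ones. There are also conserved quantities at and below the level of $L^2$; see \cite{KVZ}. Because of them, a cnoidal wave survives any disturbance that is small in $L^2$, however much energy it carries.

We ask whether anything of this kind remains without integrability. Ripples of small amplitude and high frequency may carry a great deal of energy, but they couple very weakly to a long wave. Is the wave still protected, perhaps by some nonlocal conserved quantity? To pose the question in a robust form we add a force,
\begin{equation}\label{forced}
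u_t=u_{xxx}+f(u)_x+r(x,t),
\end{equation}
and measure it by its total impulse $\int\|r(t)\|\,dt$. A force of small total impulse can change $\cM$ and $\cP$ only slightly, no matter how long it acts. Our first result says that this is the only restriction.

\begin{thm}\label{steer}
Let $f(u)=u^4$, or let $f(u)=-u^k$ with $k\ge5$ odd. Let $u_0,u_1\in C^\infty(\T)$ have the same mass and the same momentum. Then for every $\varepsilon>0$ there are $T>0$ and a smooth solution of \eqref{forced} such that
\[
u(0)=u_0,\qquad u(T)=u_1,\qquad \int_0^T\|r(t)\|\,dt<\varepsilon .
\]
\end{thm}

For instance, a wave that is stable by the criterion of \cite{J} can be turned into any other profile with the same $\cM$ and $\cP$ at arbitrarily small cost. Theorem \ref{steer} will follow from a statement about conserved quantities, which holds for all non-integrable polynomial nonlinearities.

\begin{df}
Let $O\subset L^2(\T;\R)$ be open. A Lipschitz integral on $O$ is a function $I:O\cap C^\infty\to\R$ that is Lipschitz for the $L^2$ norm and is constant along every smooth solution of \eqref{gkdv} lying in $O$.
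\end{df}

\begin{thm}\label{main}
Let $f$ be a polynomial of degree at least four, and let $I$ be a Lipschitz integral on $O$. Then $I$ is constant along every smooth path in $O$ on which $\cM$ and $\cP$ are constant.
\end{thm}

The set $O$ need not be invariant; it may be any small ball about a traveling wave. The functional $I$ need not be local, differentiable or translation invariant. The restriction on the degree is sharp, since in degrees two and three the Floquet discriminant of the Lax operator supplies further Lipschitz integrals on every ball.

\begin{rem}
Theorem \ref{steer} concerns the forced equation. We do not prove that the same transitions can be produced by perturbing the initial data alone; see Section 7.
\end{rem}

The classical obstructions to integrability for equations such as \eqref{gkdv} concern local densities or formal power series, as in the work of Zakharov and Schulman \cite{ZS}. They do not reach the function needed for Theorem \ref{steer}, which is a minimal cost and is only known to be Lipschitz. The formulation of Theorem \ref{steer} follows Shnirelman's work on the Euler equations \cite{Sh}. The duality between orbits with small total error and Lipschitz functions is that of strong chain recurrence \cite{E,FP}, and the use of recurrence to undo a drift is classical in control theory \cite{L}.

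To prove Theorem \ref{main} we add a few resonant wave packets of very high frequency to an arbitrary state, in the manner of weakly nonlinear geometric optics \cite{MR}. Their envelopes have a one-parameter family of equilibria, and each equilibrium exerts a different mean force on the underlying state. We show that one can pass between these equilibria without changing $I$. Therefore $I$ is conserved under two different mean forces, and hence under their difference. Switching between fast motions in order to do work on a slow system is also the mechanism of Fermi acceleration in \cite{GT}.

Section 2 collects elementary facts about Lipschitz integrals. In Section 3 we derive the envelope equations and construct their equilibria. Section 4 contains the main argument, and the proof of Theorem \ref{main} is completed in Section 5. In Section 6 we prove Theorem \ref{steer} and apply it to periodic traveling waves.

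\section{Properties of Lipschitz Integrals}

Until the end of Section 5, $f$ has degree at least four and $I$ is a Lipschitz integral on $O$ with Lipschitz constant at most one. Let $X(u)=u_{xxx}+f(u)_x$. By the classical energy method \cite{K}, $X$ generates a local flow $\Phi_t$ on $C^\infty(\T)$ with continuously differentiable dependence on the data. The linearized flow $D\Phi_t(u)$ extends to an isomorphism of $L^2$.

If $w(t)$ is a smooth path in $O$, then $w(t+h)=\Phi_hw(t)+h(w_t-X(w))+o(h)$. Consequently
\begin{equation}\label{defect}
|I(w(T))-I(w(0))|\le\int_0^T\|w_t-X(w)\|\,dt .
\end{equation}
Because of \eqref{defect} we shall need only approximate solutions with small defect. We never have to show that they stay close to exact solutions.

We next describe the directions in which a Lipschitz function does not vary, using a form of Clarke's derivative. Let $J$ be defined on an open set $\cU\subset C^\infty$ and be $1$-Lipschitz for the $L^2$ norm. For smooth $v$ put
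\[
q_J(u;v)=\limsup_{u'\to u,\ h\to0}\frac{|J(u'+hv)-J(u')|}{|h|},
\]
where $u'\to u$ in $C^\infty$. This is a seminorm in $v$ bounded by $\|v\|$, so it extends to $L^2$. Its kernel is a closed subspace of $L^2$, which we denote by $\cN_J(u)$. Along any smooth path we have
\begin{equation}\label{mv}
\Big|\frac{d}{ds}J(w(s))\Big|\le q_J(w;w_s)\le\operatorname{dist}\big(w_s,\cN_J(w)\big)\quad\text{for a.e. }s.
\end{equation}
Since $I\circ\Phi_t=I$, we also have, for small $t$,
\begin{equation}\label{transport}
D\Phi_t(u)\,\cN_I(u)=\cN_I(\Phi_tu).
\end{equation}

\begin{lem}\label{null}
Let $Z:\cU\to L^2$ be continuous. Each of the following conditions implies that $Z(u)\in\cN_J(u)$ for all $u\in\cU$.
\begin{enumerate}
\item[(i)] There are $1$-Lipschitz functions $J_n\to J$ pointwise, and fields $Z_n\to Z$ uniformly on compact sets, such that $Z_n(u)\in\cN_{J_n}(u)$ on $\cU$.
\item[(ii)] There is a continuous polynomial $Q\not\equiv0$ on $C^\infty$ such that $Z(u)\in\cN_J(u)$ whenever $Q(u)\ne0$.
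\end{enumerate}
\end{lem}

\begin{proof}
It is enough to show that, for segments in $\cU$,
\[
|J(u'+hv)-J(u')|\le\Big|\int_0^h\|v-Z(u'+sv)\|\,ds\Big|,
\]
since this gives $q_J(u;v)\le\|v-Z(u)\|$ for all smooth $v$. In case (i) the inequality holds for $J_n$ and $Z_n$ by \eqref{mv}, and it passes to the limit. In case (ii) it follows from \eqref{mv} when $Q(u')\neq0$, because $Q$ then has finitely many zeros on the segment. Such $u'$ are dense.
\end{proof}

\section{High Frequency Analysis}

In this section we superimpose wave packets on a smooth state $U$. Fix integers $0=n_0<n_1<n_2$. By the Chinese remainder theorem we can choose $p_0>0$ so that each of the numbers $p_j=p_0+n_j$, $j=0,1,2$, has a prime factor of multiplicity one that divides neither of the other two. Let $p_3,p_4,\dots$ be the primes not dividing $p_0p_1p_2$, and set $\kappa_j=p_j^{-1/2}$. Products of distinct $\kappa_j$ are linearly independent over $\mathbb{Q}$. In particular, for finitely supported integer vectors $\ell$,
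\begin{equation}\label{nonres}
\Omega(\ell):=(\ell\cdot\kappa)^3-\sum_j\ell_j\kappa_j^3\ne0\qquad\text{unless }\ell=0\text{ or }\ell=\pm e_j .
\end{equation}
Indeed, the coefficient of $\kappa_j$ in $\Omega(\ell)$ is $\ell_j\big[(\ell_j^2-1)/p_j+3\sum_{i\ne j}\ell_i^2/p_i\big]$.

To each $j$ we attach a real number $\nu_j$, called its detuning. The values $\nu_0,\nu_1,\nu_2$ will be specified in Proposition \ref{equil}. The remaining ones are chosen so that every rational number occurs infinitely often. Define $b_j$ by $\nu_j=3\kappa_jp_j(2b_j+p_j)$. By Kronecker's theorem and a diagonal argument, there are a sequence of real numbers $K\to\infty$ and integers $k_j=k_j(K)$ such that
\[
k_j-K\kappa_j\to b_j\qquad\text{for every }j.
\]
The $j$th packet consists of the frequencies $k_j+p_jm$. They satisfy
\begin{equation}\label{disp}
(k_j+p_jm)^3-k_j^3=3K^2m+K\big(\nu_jm+3\kappa_jp_j^2m(m-1)\big)+o(K).
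\end{equation}
Thus all the packets beat at the same leading frequency $3K^2$.

Only finitely many packets are used at a time. Let $W(x,\theta,\sigma)$ be a smooth function of $x$, of the carrier phases $\theta_j$ and of the beat phase $\sigma$, all in $\T$. Averages and norms are taken in all these variables unless a subscript indicates otherwise. Put
\[
I_K(W)=\big\langle I\big(x\mapsto W(x,kx+\theta,\sigma)\big)\big\rangle_{\theta,\sigma}.
\]
If $W$ also depends on time, apply \eqref{defect} to $W(x,kx-k^3t+\theta,\sigma-3K^2t,t)$, where $k^3=(k_j^3)$, and average over $(\theta,\sigma)$. With $\cD=\partial_x+k\cdot\partial_\theta$ this gives
\begin{equation}\label{avdefect}
\begin{gathered}
|I_K(W(T))-I_K(W(0))|\le\int_0^T\|\cR W\|\,dt,\\
\cR W=W_t-\big(k^3\cdot\partial_\theta+3K^2\partial_\sigma+\cD^3\big)W-\cD f(W).
\end{gathered}
\end{equation}
On $e^{i(\ell\cdot\theta+m\sigma+nx)}$ the time-independent linear part of $\cR$ has the symbol $i[(\ell\cdot k+n)^3-\ell\cdot k^3-3K^2m]$. We distinguish five types of modes.
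\begin{center}
\begin{tabular}{lll}
type & modes & leading part of the symbol\\ \hline
(a) & $\ell\ne0$ and $\ell\ne\pm e_j$ for all $j$ & $iK^3\Omega(\ell)$\\
(b) & $\ell=\pm e_j$, $n\ne p_jm$ & $3iK^2(n/p_j-m)$\\
(c) & $\ell=0$, $m\ne0$ & $-3iK^2m$\\
(d) & $\ell=\pm e_j$, $n=p_jm$ & order $K$, given by \eqref{disp}\\
(e) & $\ell=0$, $m=0$ & $in^3$
\end{tabular}
\end{center}
All our functions will be trigonometric polynomials in $\theta$. By \eqref{nonres}, the leading parts on types (a), (b) and (c) can therefore be inverted on smooth functions, and no small divisors occur.

The real functions of type (d) are
\[
v_A=\sum_j2\Re\big(A_j(\psi_j)e^{i\theta_j}\big),\qquad\psi_j=p_jx+\sigma,
\]
with envelopes $A_j\in C^\infty(\T;\C)$. We set $\|A\|^2=\sum\|A_j\|^2$ and define
\[
\cI(U,A)=\lim_K I_K(U+v_A),
\]
the limit being taken along a fixed free ultrafilter. The $L^2_x$ norm of $v_A(x,kx+\theta,\sigma)$ tends to $\sqrt2\|A\|$, uniformly in the phases. Our envelopes will always be small compared with the distance from $U$ to the complement of $O$, so all expressions below are defined. We have $\cI(U,0)=I(U)$ and
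\begin{equation}\label{lip}
|\cI(U,A)-\cI(U',A')|\le\|U-U'\|+2\|A-A'\|.
\end{equation}

Let $D=-i\partial_\psi$, and let $(\cdot,\cdot)$ be the normalized inner product on $L^2(\T;\C)$. The envelopes evolve in the fast time $\tau=Kt$ under the Hamiltonian
\[
\cH(U,A)=\sum_j\Big(\frac{\nu_j}{\kappa_j}(DA_j,A_j)+3p_j^2(D(D-1)A_j,A_j)\Big)-\av{F(U+v_A)},
\]
whose vector field is $\Xi(U,A)=(-i\kappa_j\partial_{\bar A_j}\cH)_j$. The precise statement is the following.

\begin{lem}\label{fast}
For fixed $U$ and any smooth curve $A(\tau)$,
\[
|\cI(U,A(T))-\cI(U,A(0))|\le2\int_0^T\|A_\tau-\Xi(U,A)\|\,d\tau .
\]
\end{lem}

\begin{proof}
Take $W=U+v_{A(Kt)}+K^{-1}W_1(Kt)+K^{-2}W_2(Kt)$ for $0\le t\le T/K$. Choose $W_1$ of type (b) and $W_2$ of type (a) so as to cancel the terms of order $K$ and of those types in $\cR W$. There are no terms of order $K$ with $\ell=0$, because $\cD=\partial_x$ on such modes. By \eqref{disp}, what remains is $\cR W=Kv_{A_\tau-\Xi}+o(K)$. Now apply \eqref{avdefect}.
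\end{proof}

From now on $A=(A_0,A_1,A_2)$, except in the proof of Lemma \ref{cheap}. The envelope equation conserves the four actions
\[
C_j=\kappa_j^{-1}\|A_j\|^2\quad(j=0,1,2),\qquad C_3=S=\sum_{j=0}^2\kappa_j^{-1}(DA_j,A_j).
\]
Let $\Xi_0,\dots,\Xi_3$ be their Hamiltonian vector fields. They generate the symmetries
\[
(\Gamma_\vartheta A)_j=e^{-i\vartheta_j}A_j(\cdot-\vartheta_3),
\]
which leave both $\cH$ and $\cI$ invariant. A critical point of $\cH(U,\cdot)$ on the set $\{C_i=c_i\}$ is a relative equilibrium: it satisfies $\Xi=\sum\lambda_i\Xi_i$. We write $\omega=\lambda_3$.

We call the equilibrium non-degenerate if the $dC_i$ are independent and the constrained Hessian has no kernel beyond the span of the $\Xi_i(A)$. Such an equilibrium depends smoothly on the $c_i$, on $U$, on the detunings and on the coefficients of $F$. Let $\cL$ be the linearization of $\Xi-\sum\lambda_i\Xi_i$ at $A$. The Hessian is elliptic, so by the Fredholm alternative every smooth envelope $R$ can be written as
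\begin{equation}\label{split}
R=\cL B+\sum_i\mu_i\Xi_i(A)+\sum_idC_i[R]\,\partial_{c_i}A .
\end{equation}
Here the smooth envelope $B$ and the real numbers $\mu_i$ depend linearly on $R$ and smoothly on the parameters. Indeed, the solvability conditions are $dC_i[R]=0$, and the last sum enforces them.

We shall need equilibria with two further properties. Put
\[
g=f''',\qquad \hat g_n=\hat g_n(U)=\av{g(U)e^{-inx}},\qquad
\cB(U,A)=\av{e^{-i\psi_0}F'''(U+v_A)}.
\]

\begin{prop}\label{equil}
Let $u_*$ be smooth, with $\av{g(u_*)}\ne0$ and $\av{g'(u_*)}\ne0$. There is a convex neighborhood $\cU$ of $u_*$ in $C^\infty$ with the following property. Let $\alpha_1,\alpha_2$ be small and nonzero, let $\delta>0$ be small depending on $\alpha$, and take
\[
\nu_0=0,\qquad\nu_j=\delta^2\kappa_j/\alpha_j\quad(j=1,2).
\]
Then for $U\in\cU$ and $\frac15\le\rho\le\frac35$ there is a smooth family of non-degenerate equilibria $A_S(U)$ with $\|A_j\|=\delta$ and $S=\delta^2\rho/\kappa_0$, and along this family
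\begin{equation}\label{twist}
\partial_S\omega\ne0,\qquad\cB\ne0 .
\end{equation}
Up to a term independent of $\rho$, the value $\cH_S(U)=\cH(U,A_S(U))$ equals $\delta^4e_\rho(U;\alpha)+O(\delta^6)$. The corresponding expansion of its $L^2$ gradient in $U$ holds in $C^\infty$, uniformly on compact sets. The function $e_\rho$ is analytic at $\alpha=0$, and modulo multiples of $\alpha_1^2$ and $\alpha_2^2$,
\begin{equation}\label{loops}
e_\rho=-\rho(1-\rho)\Big[\tfrac12\hat g_0+\alpha_1|\hat g_{n_1}|^2+\alpha_2|\hat g_{n_2}|^2+2\alpha_1\alpha_2\Re\big(\hat g_{n_1}\hat g_{n_2-n_1}\overline{\hat g_{n_2}}\big)\Big].
\end{equation}
\end{prop}

\begin{proof}
Write $A_j=\delta a_j$ and $a_j=x_j+y_je^{i\psi}+a_j^\sharp$, where $a_j^\sharp$ contains the modes $m\ne0,1$. Use the symmetries to make $x_0,x_1,x_2,y_0$ positive, and solve the four constraints for these four numbers. The remaining variables are $y=(y_1,y_2)\in\C^2$ and $a^\sharp\in H^1$, both near zero. Odd powers of $v_a$ have zero average in $\theta$. Hence Taylor's formula gives
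\[
\cH=-\av{F(U)}-3\delta^2\av{f'(U)}+\delta^2Q(a^\sharp)+\delta^4\mathcal{G}(y,a^\sharp,\delta^2),
\]
where $Q(a^\sharp)=3\sum p_j^2(D(D-1)a_j^\sharp,a_j^\sharp)$ is coercive on $H^1$, and
\[
\mathcal{G}=\sum_{j=1,2}\alpha_j^{-1}(Da_j,a_j)-\tfrac1{24}\av{g(U)v_a^4}+O(\delta^2)
\]
is smooth. The critical points solve $Q'(a^\sharp)=-\delta^2\partial_{a^\sharp}\mathcal{G}$ and $\partial_y\mathcal{G}=0$. By the implicit function theorem, a non-degenerate critical point of $\mathcal{G}(y,0,0)$ continues to a non-degenerate equilibrium, with corrections $O(\delta^2)$. By elliptic regularity this holds in $C^\infty$.

Now let $a^\sharp=0$ and put $s_j=x_jy_j$, so that $|a_j|^2=1+2\Re(s_je^{i\psi_j})$. We have
\[
\av{v_a^4}_\theta=6\sum_j|a_j|^4+24\sum_{i<j}|a_i|^2|a_j|^2 .
\]
It follows that, up to a constant multiple of $\hat g_0$,
\[
\mathcal{G}(y,0,0)=\sum_{j=1,2}\frac{|y_j|^2}{\alpha_j}-\mathcal{W}(y),\qquad
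\mathcal{W}=\frac{\hat g_0}{2}\sum_{j=0}^2|s_j|^2+\sum_{i\ne j}\hat g_{n_j-n_i}s_i\bar s_j .
\]
The critical point equations are $y_j=\alpha_j\partial_{\bar y_j}\mathcal{W}$. They have a small solution, analytic in $\alpha$, with $y_j$ divisible by $\alpha_j$. It is non-degenerate when the $\alpha_j$ are small and nonzero. We let $e_\rho$ be the critical value of the right-hand side above.

Modulo $\alpha_1^2$ and $\alpha_2^2$ we have $s_0^2=\rho(1-\rho)$, while $s_j=y_j$ and $|s_j|^2=0$ for $j=1,2$. To first order $y_j=\alpha_j\hat g_{n_j}s_0$. Substitution gives \eqref{loops}. The assertion about gradients follows by expanding the identity
\begin{equation}\label{grad}
\nabla\cH_S(U)=-\av{f(U+v_A)}_{\theta,\sigma},
\end{equation}
which holds because $A=A_S(U)$ is a constrained critical point.

Finally, $\omega=\partial_S\cH_S$ and $\partial_\rho^2e_\rho=\hat g_0+O(|\alpha|)$, while
\[
\cB=\delta^2\Big(\av{g'(U)}\sqrt{\rho(1-\rho)}+O(|\alpha|)\Big)+O(\delta^4).
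\]
This gives \eqref{twist} if $\cU$ is a small ball in the uniform norm.
\end{proof}

\section{Mean Forces and Switching}

We now show that $I$ does not vary in the directions of the mean forces generated by \eqref{loops}.

\begin{prop}\label{key}
Let $u_*\in O$ be smooth, with $\av{g(u_*)}\av{g'(u_*)}\ne0$. Then $\partial_x\nabla\Pi(u_*)\in\cN_I(u_*)$ for each of the functionals
\[
\Pi=\hat g_0,\qquad\Pi=|\hat g_n|^2,\qquad\Pi=\Re\big(\hat g_m\hat g_n\overline{\hat g_{m+n}}\big)\qquad(m,n\ge1).
\]
\end{prop}

We prove this through three lemmas. In all of them $\alpha$ and $\delta$ are fixed as in Proposition \ref{equil}, and $\cU$ lies at a positive distance from the complement of $O$. Set
\[
J_S(U)=\cI(U,A_S(U)),\qquad Y_S(U)=\partial_x\big(U_{xx}-\nabla\cH_S(U)\big).
\]
The first lemma says that $J_S$ is an integral of the averaged equation $U_t=Y_S(U)$. It concerns times of order one, so we must go one order further than in Lemma \ref{fast}.

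\begin{lem}\label{slow}
For every smooth path $U(t)$ in $\cU$,
\[
|J_S(U(T))-J_S(U(0))|\le\int_0^T\|U_t-Y_S(U)\|\,dt .
\]
\end{lem}

\begin{proof}
Write $k=K\kappa+b'$, and regard $b'$ as a parameter near $b$, independent of $K$. Let $A(t)=A_S(U(t))$ and $\lambda_i(t)$ be computed with the detunings that correspond to $b'$. All constructions below are smooth in $b'$.

Put $\partial_j=\partial_{\theta_j}$ for $j\le2$, and $\partial_3=\partial_\sigma$. Shifting the phases does not change $I_K$. Therefore \eqref{avdefect} remains true with $\cR$ replaced by
\[
\cR'W=\cR W-\sum_i\big(K\lambda_i(t)-\mu_i(t)\big)\partial_iW,
\]
for any real functions $\mu_i$. We take
\[
W=U+v_A+K^{-1}(v_B+W_1)+K^{-2}W_2+K^{-3}W_3,
\]
with $W_1$ of type (b), $W_2$ of types (a), (b), (c), and $W_3$ of type (a).

At order $K$, the terms of type (d) in $\cR'W$ vanish because $A$ is an equilibrium. Those of types (b) and (a) are cancelled by $W_1$ and by the part of $W_2$ of type (a).

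At order one, the term of type (e) is $U_t-Y_S(U)$, by \eqref{grad}. The term of type (d) has the envelope $R-\cL B-\sum\mu_i\Xi_i(A)$, where $R$ is determined by $U$, $A$, $A_t$ and $W_1$. We choose $B$ and $\mu_i$ by \eqref{split}. We then cancel the terms of order one and of types (a), (b), (c) by choosing $W_3$ and the rest of $W_2$. The result is
\begin{equation}\label{res}
\cR'W=U_t-Y_S(U)+v_{R_0}+O(K^{-1}),\qquad R_0=\sum_idC_i[R]\,\partial_{c_i}A .
\end{equation}

It remains to show that $R_0=0$. This is the conservation of wave action, in the form given by Hayes \cite{H}. We work with formal power series in $K^{-1}$. The operator $\cD$ is invertible on modes with $\ell\ne0$, since $\ell\cdot\kappa\ne0$. The part of $\partial_iW$ with $\ell=0$ is an $x$-derivative by construction. So $\cD^{-1}\partial_iW$ is defined. The operator $\cD^{-1}\partial_i$ is symmetric, each $\cD^{-1}\partial_i\partial_{i'}$ is skew, and $\av{\partial_iW\,(\cD^2W+f(W))}=0$. Hence
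\[
\av{(K\cD^{-1}\partial_iW)\,\cR'W}=\frac12\frac{d}{dt}\av{(K\cD^{-1}\partial_iW)\,W}.
\]
By \eqref{res}, the left side is $dC_i[R_0]+O(K^{-1})$. The right side is $\frac{d}{dt}C_i(A)+O(K^{-1})$, and the actions of $A$ are constant. Thus $dC_i[R]=dC_i[R_0]=0$ for all $i$, so $R_0=0$. The lemma follows from \eqref{avdefect} and \eqref{res} as $K\to\infty$ and $b'\to b$.
\end{proof}

Our next aim is to change $S$ without changing $\cI$. We do this with a periodic train of weak pulses. Fix $\chi\in C_c^\infty(\R;[0,1])$, and let $\check\chi(\tau)=\frac1{2\pi}\int\chi(\nu)e^{i\nu\tau}d\nu$. For small $\eta>0$ choose $L\in2\pi\mathbb{N}$ with $\eta^{-3/2}\le L\le2\eta^{-3/2}$. Using Poisson summation, define
\begin{equation}\label{train}
\Lambda(\tau)=\frac\eta L\sum_{\nu\in(2\pi/L)\Z}\chi(\nu)e^{i\nu\tau}=\eta\sum_{n\in\Z}\check\chi(\tau-nL).
\end{equation}
The following lemma shows that this signal can be supplied by additional waves whose $L^2$ norm tends to zero with $\eta$.

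\begin{lem}\label{cheap}
Fix $U\in\cU$. There are polynomials $F_\eta\to F$, of the same degree as $F$, with the following property. Let $\cH^\eta$ and $\cB^\eta$ be defined with $F_\eta$ in place of $F$, and let $\Xi^\eta(\tau,A)$ be the vector field of the Hamiltonian
\[
\cH^\eta(U,A)-2\Re\big(\Lambda(\tau)\cB^\eta(U,A)\big).
\]
For each $\eta$ let $A(\tau)$ be a piecewise smooth curve on an interval $[\tau_0,\tau_1]$ of length $O(L/\eta)$. Assume that $\|A\|\le2\delta$ and that $A$ is bounded in the uniform norm independently of $\eta$. Then, as $\eta\to0$,
\[
|\cI(U,A(\tau_1))-\cI(U,A(\tau_0))|\le2\int_{\tau_0}^{\tau_1}\|A_\tau-\Xi^\eta\|\,d\tau+2\sum\|\text{jumps of }A\|+o(1).
\]
\end{lem}

\begin{proof}
There are $O(L)$ frequencies $\nu$ in \eqref{train} with $\chi(\nu)\ne0$, and they are rational. For each of them choose a packet with index $j\ge3$ and detuning $\nu$, and call its prime $P_\nu$. Let $\beta=(\eta/L)^{1/3}$. Give this packet the envelope $\beta(1+e^{i(\psi-\nu\tau)})$, and replace $U$ by
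\[
U+2\beta\sum_\nu\chi(\nu)\cos\zeta_\nu,\qquad\zeta_\nu=(P_\nu-p_0)x .
\]
The squared norm of everything we have added is $O(L\beta^2)=O(\eta^{1/6})$. By \eqref{lip}, the additions change $\cI$ by $o(1)$ at the two ends of the interval.

We apply Lemma \ref{fast} to the enlarged system on each smooth piece, and \eqref{lip} at the jumps. With $\eta$ fixed, we then send the $P_\nu$ to infinity, each much faster than the preceding one.

The added envelopes solve the linear part of their equations. Their defects are therefore $O(P_\nu^{-1/2})$, and vanish in the limit. In the equations for $A_0,A_1,A_2$, the argument of $f$ is $V+\sum_\nu X_\nu$, where $V=U+v_A$ and
\[
X_\nu=2\beta\big[\cos\theta_\nu+\cos(\theta_\nu+\zeta_\nu+\psi_0-\nu\tau)+\chi(\nu)\cos\zeta_\nu\big].
\]
Since $f$ is a polynomial, only finitely many harmonics of the $\zeta_\nu$ occur. Each nonconstant harmonic has an $x$-frequency tending to infinity and a fixed smooth coefficient, so it drops out in the limit. Thus we may treat all the $\theta_\nu$ and $\zeta_\nu$ as independent uniform random variables. The effect is to replace $F(V)$ by
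\[
\mathbb{E}\,F\Big(V+\sum_\nu X_\nu\Big)=\Big[\exp\Big(\sum_{m\ge2}\frac{\gamma_m}{m!}\partial^m\Big)F\Big](V),
\]
where $\gamma_m(\psi_0,\tau)$ is the sum of the $m$th cumulants of the $X_\nu$. Only finitely many terms are present.

The $m$th cumulant of $X_\nu$ is a trigonometric polynomial in $\psi_0-\nu\tau$, of degree at most $m$, with coefficients $O(\beta^m)$. Split $\gamma_m=\bar\gamma_m+\tilde\gamma_m$ into its constant and oscillating parts. Then $\bar\gamma_m=O(L\beta^2)\to0$, and we set $F_\eta=\exp(\sum\bar\gamma_m\partial^m/m!)F$. Direct computation gives
\[
\tilde\gamma_2=0,\qquad\tilde\gamma_3=12\beta^3\sum_\nu\chi(\nu)\cos(\psi_0-\nu\tau)=12\Re\big(\Lambda e^{-i\psi_0}\big).
\]
All the $\tilde\gamma_m$ are $O(\eta)$. Hence the limiting vector field differs from $\Xi^\eta$ by
\[
O\Big(|\Lambda|^2+\sum_{m\ge4}\sup_{\psi_0}|\tilde\gamma_m|\Big).
\]
Over one period $L$, Parseval's identity shows that the integral of $|\Lambda|^2$ is $O(\eta^2)$. Applied to each harmonic in $\psi_0$, together with the Cauchy--Schwarz inequality, it bounds the integral of the sum by $O(L^{3/2}\beta^4)=O(\eta^{13/12})$. There are $O(1/\eta)$ periods, so the total error is $o(1)$.
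\end{proof}

\begin{lem}\label{switch}
For $U\in\cU$, the value $J_S(U)$ does not depend on $S$.
\end{lem}

\begin{proof}
Let $S_*$ be an interior point of the range of $S$. It is enough to prove that
\begin{equation}\label{hh}
|J_{S_*+h}(U)-J_{S_*}(U)|\le Ch^2
\end{equation}
for small $h>0$, since $J_S(U)$ is Lipschitz in $S$. Below, $C$ is independent of $h$ and $\eta$, while $C_h$ and $O_h$ may depend on $h$.

Take $\chi(\nu)=\chi_0((\nu-\omega_*)/h)$, where $\omega_*=\omega(S_*)$ and $\chi_0$ is a fixed cutoff equal to one on a large interval. For small $\eta$ the equilibria persist for $\cH^\eta$, and \eqref{twist} holds uniformly. In the rest of the proof $A(S)$, $\lambda_i(S)$, $\omega(S)$ and $\cB(S)$ refer to $F_\eta$. By the choice of $\chi_0$ we have $\chi(\omega(S))=1$ for $|S-S_*|\le2h$.

\emph{Step 1: an approximate solution.} Write $\phi=\vartheta_3$. Since $\cB^\eta(U,\Gamma_\vartheta A)=e^{-i\phi}\cB^\eta(U,A)$, the driving term in the frame $\Gamma_\vartheta$ is $-2\Re(z\cB^\eta)$, with $z=\Lambda e^{-i\phi}$. Let $R$ be its vector field at $A(S)$. Then $dC_j[R]=0$ for $j\le2$, and $dS[R]=2\Im(z\cB(S))$. Decompose $R$ by \eqref{split}. The resulting $B$ and $\mu_i$ are smooth in $S$ and real-linear in $z$. Let
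\begin{equation}\label{ode}
S_\tau=2\Im\big(z\cB(S)\big),\qquad\partial_\tau\vartheta_i=\lambda_i(S)+\mu_i,\qquad\tilde A=\Gamma_\vartheta\big(A(S)-B\big).
\end{equation}
By \eqref{split},
\[
\|\tilde A_\tau-\Xi^\eta(\tau,\tilde A)\|\le\|B_\tau\|+C|z|^2\le C\big(|\Lambda_\tau-i\omega(S)\Lambda|+|\Lambda|^2\big).
\]
Now $\check\chi(\tau)=h\check\chi_0(h\tau)e^{i\omega_*\tau}$ and $|\omega(S)-\omega_*|\le Ch$. So the integral of the defect over one period is at most $Ch\eta+C_h\eta^2$, as long as $|S-S_*|\le2h$.

\emph{Step 2: the effect of one pulse.} Consider the period $[-L/2,L/2]$, with initial values $S^0$ and $\phi^0$. Put
\[
\bar\phi=\phi^0+\omega(S^0)L/2 .
\]
On this period $|\Lambda|\le C_h\eta(1+|\tau|)^{-4}$. Hence $|S-S^0|\le C_h\eta$ throughout, and $|S-S^0|\le C_h\eta(1+|\tau|)^{-3}$ for $\tau\le0$. It follows that
\[
|\phi(\tau)-\bar\phi-\omega(S^0)\tau|\le C_h\eta(1+|\tau|).
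\]
Insert this in \eqref{ode}, and use $\int\check\chi(\tau)e^{-i\omega(S^0)\tau}d\tau=\chi(\omega(S^0))=1$. We obtain
\[
S(L/2)-S^0=2\eta\Im\big(e^{-i\bar\phi}\cB(S^0)\big)+O_h(\eta^2).
\]
Because $\partial_S\omega\ne0$, a change of $S^0$ by at most $C/L$ gives $\bar\phi$ any prescribed value modulo $2\pi$. Moreover $\cB\ne0$ and $1/L\ll\eta$. So, at the price of a jump of size $C/L$ at the start of the period, we can make $S$ increase by an amount between $\eta/C$ and $C\eta$.

\emph{Step 3: iteration.} Start from $S_*$ and repeat Step 2. After at most $Ch/\eta$ periods, $S$ is within $C\eta$ of $S_*+h$. The defects and jumps add up to at most
\[
\frac{Ch}{\eta}\Big(Ch\eta+C_h\eta^2+\frac CL\Big)\le Ch^2+o(1).
\]
As $\eta\to0$, the endpoints of $\tilde A$ converge to $A_{S_*}(U)$ and $A_{S_*+h}(U)$, modulo the symmetries. Lemma \ref{cheap} now gives \eqref{hh}.
\end{proof}

The pulses in this proof act like those of an accelerator mode of a kicked rotor \cite{Ch}. The choice $\eta^{-1}\ll L\ll\eta^{-2}$ makes both the phase corrections and the additional waves negligible.

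\begin{proof}[Proof of Proposition \ref{key}]
Let $J^\delta$ be the common value of the functions $J_S$. Applying Lemma \ref{slow} to a segment traversed very quickly shows that $J^\delta$ is $1$-Lipschitz on $\cU$. Applying it to the paths $u'+tY_S(u)$ shows that $Y_S(u)\in\cN_{J^\delta}(u)$, for every $S$.

Let $S$ and $S'$ correspond to $\rho=\frac14$ and $\rho=\frac12$. Since $\cN_{J^\delta}(u)$ is a linear space, it contains $\delta^{-4}(Y_S-Y_{S'})(u)$. As $\delta\to0$ we have $J^\delta\to I$, by \eqref{lip}. Proposition \ref{equil} and Lemma \ref{null}(i) therefore give
\[
\partial_x\nabla(e_{1/2}-e_{1/4})(u_*;\alpha)\in\cN_I(u_*)
\]
for all small nonzero $\alpha_1,\alpha_2$. The space $\cN_I(u_*)$ is closed, so it contains the Taylor coefficients of this expression at $\alpha=0$. Take $n_1=m$ and $n_2=m+n$, and use \eqref{loops}.
\end{proof}

\section{Nonexistence of Additional Integrals}

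We now show that the directions of Proposition \ref{key}, together with the flow itself, leave room only for $\cM$ and $\cP$. Call a smooth function $u$ \emph{regular} if $\hat g_1(u)\ne0$ and if $u_x\ne0$ at every zero of $g'(u)$. This is an open condition.

\begin{lem}\label{span}
If $u\in O$ is regular, then $\cN_I(u)$ contains the orthogonal complement of $\{1,u\}$.
\end{lem}

\begin{proof}
Let $t_n=\hat g_1\hat g_n\overline{\hat g_{n+1}}$. Since $g$ is not constant, none of the polynomials $\av{g(u)}$, $\av{g'(u)}$ and $\Im t_n$ vanishes identically. For $\Im t_n$, this is seen by expanding about a constant at which $g'\ne0$. For $N\ge2$ we have
\[
\prod_{n=1}^{N-1}\bar t_n=\hat g_N\,\overline{\hat g_1}^{\,N}\prod_{n=2}^{N-1}|\hat g_n|^2 .
\]
Where $\Im t_1,\dots,\Im t_{N-1}$ are nonzero, $\hat g_N\overline{\hat g_1}^{\,N}$ is therefore locally a smooth function of the $|\hat g_n|^2$ and the $\Re t_n$. By Proposition \ref{key}, the chain rule and Lemma \ref{null}(ii), we conclude that $\partial_x\nabla\Pi\in\cN_I$ at every smooth point of $O$ for
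\begin{equation}\label{list}
\Pi=\hat g_0,\qquad\Pi=\Re\big(\hat g_N\overline{\hat g_1}^{\,N}\big),\qquad\Pi=\Im\big(\hat g_N\overline{\hat g_1}^{\,N}\big)\qquad(N\ge1).
\end{equation}

Let $\xi\in L^2$ be orthogonal to $\cN_I(u)$, and consider the distribution $\Theta=g'(u)\xi_x$. The relation $\av{\xi\,\partial_x\nabla\Pi}=0$ says that the derivative of $\Pi$, as a function of the $\hat g_n$, vanishes in the direction $(\hat\Theta_n)$. From \eqref{list} we obtain in turn $\hat\Theta_0=0$, then $\hat\Theta_1=i\lambda\hat g_1$ for some real $\lambda$, and then $\hat\Theta_N=iN\lambda\hat g_N$ for all $N$. Thus $\Theta=\lambda\,g(u)_x$, that is,
\[
g'(u)\,(\xi-\lambda u)_x=0 .
\]
So $\xi-\lambda u$ is a step function, with jumps only at the finitely many zeros of $g'(u)$.

To exclude the jumps, let $u(t)=\Phi_tu$ and let $\xi(t)$ solve the adjoint linearized equation
\begin{equation}\label{adj}
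\xi_t=\xi_{xxx}+f'(u(t))\xi_x,\qquad\xi(0)=\xi .
\end{equation}
For small $t$ the function $u(t)$ is regular, and $\xi(t)$ is orthogonal to $\cN_I(u(t))$ by \eqref{transport}. Hence $\xi(t)$ is $\lambda(t)u(t)$ plus a step function whose jumps lie on smooth curves $x=x_i(t)$. Testing against smooth functions supported between these curves shows that $\lambda$ and the heights of the steps are smooth in $t$. A nonzero jump would contribute the second derivative of a Dirac mass to $\xi_{xxx}$, whereas the other two terms of \eqref{adj} are measures. So there are no jumps, and $\xi\in\operatorname{span}\{1,u\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $w(s)$, $0\le s\le1$, be a smooth path in $O$ on which $\cM$ and $\cP$ are constant. If $w(0)$ is a constant function, the path is trivial. Otherwise the variance of $w(s)$ is a positive constant. Consider
\[
\tilde w(s)=w(s)+c_0+c_1\cos x .
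\]
For each $s$, the function $\tilde w(s)$ is regular for almost every $(c_0,c_1)$. Indeed, the condition on the zeros follows from Sard's theorem in $c_0$. Also $\hat g_1(\tilde w)$ is a nonzero polynomial in $(c_0,c_1)$, since it behaves like $g'(c_0)(\hat w_1+c_1/2)$ as $c_0\to\infty$.

By Fubini's theorem there are arbitrarily small $(c_0,c_1)$ for which $\tilde w(s)$ is regular for almost every $s$. The derivative $\tilde w_s=w_s$ is orthogonal to $1$ and to $w$. Lemma \ref{span} and \eqref{mv} therefore give
\[
|I(\tilde w(1))-I(\tilde w(0))|\le C(|c_0|+|c_1|).
\]
Letting $(c_0,c_1)\to0$ completes the proof.
\end{proof}

A level set of $(\cM,\cP)$ in $C^\infty$ is a point or a sphere, so any two of its points are joined by a smooth path within it. In particular, \emph{every Lipschitz integral on all of $L^2$ is a function of $\cM$ and $\cP$}. This has the following dynamical form.

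\begin{corr}\label{chain}
Let $f$ be a polynomial of degree at least four, and let $u_0,u_1\in C^\infty$ have the same mass and momentum. For every $\varepsilon>0$ there are smooth states $v_0=u_0,v_1,\dots,v_N=u_1$ and times $t_i$, of either sign, such that
\[
\sum_{i=0}^{N-1}\|\Phi_{t_i}v_i-v_{i+1}\|<\varepsilon .
\]
\end{corr}

\begin{proof}
Fix $u_0$. The infimum of these sums, as a function of the final state, is a Lipschitz integral on $L^2$ that vanishes at $u_0$.
\end{proof}

\section{The Quartic and Defocusing Equations}

To pass from Corollary \ref{chain} to Theorem \ref{steer} we must dispense with negative times. We do this by Poincar\'e recurrence for the Gibbs measure. Its invariance for gKdV was proved by Chapouto and Kishimoto \cite{CK}, following work of Bourgain \cite{Bo} and Richards \cite{R}.

Let $f$ be as in Theorem \ref{steer}. Smooth solutions are then global, because the conserved quantities control the $H^1$ norm; see \cite{St}. Let $\mathcal{Y}$ be the space of real functions with $(1+|n|)^s\hat u_n\in\ell^4$, where $s<\frac34$ is close to $\frac34$. It embeds in $L^2$, and smooth functions are dense in it. We use the following facts from \cite[Theorems 1.1 and 1.5, Remark 1.7]{CK}, which apply after rescaling and reversing time.
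\begin{enumerate}
\item[(i)] For each fixed value of the mean, \eqref{gkdv} is locally well-posed in $\mathcal{Y}$, with continuous dependence on the data and with a time of existence depending only on the norm.
\item[(ii)] Consider the Gaussian measure on $\mathcal{Y}$ with formal density $\exp(-\frac12\int(u^2+u_x^2))$. There is a finite measure, the Gibbs measure, for which almost every solution is global and which is invariant under the flow. In the defocusing case it is equivalent to the Gaussian measure. For $f=u^4$ there is such a measure for each ball in $L^2$ centered at zero, equivalent to the restriction of the Gaussian measure to that ball.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{steer}]
For smooth $u$ and $w$, let $d(u,w)$ be the infimum of $\int_0^T\|r\|\,dt$ over all $T>0$ and all smooth solutions of \eqref{forced} going from $u$ to $w$. A corner in a path can be rounded off at arbitrarily small cost, so $d$ satisfies the triangle inequality. Traversing a segment very quickly gives $d(u,w)\le\|u-w\|$. Clearly $d(u,\Phi_tu)=0$ for $t>0$. We claim that also
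\begin{equation}\label{back}
d(\Phi_tu,u)=0\qquad(t>0).
\end{equation}

By (ii) and the Poincar\'e recurrence theorem, almost every point of $\mathcal{Y}$, for the Gaussian measure, is recurrent. That measure is the product of a Gaussian law for the mean and a measure of full support on the functions of mean zero. Hence, for almost every value of the mean, recurrent points are dense among the elements of $\mathcal{Y}$ with that mean.

Suppose first that the mean of $u$ is such a value, and let $\varepsilon>0$. By (i) there are a recurrent point $w$ with the same mean and a time $T>t$ such that
\[
\|\Phi_tw-\Phi_tu\|<\varepsilon,\qquad\|\Phi_Tw-u\|<\varepsilon .
\]
Again by (i), these inequalities persist when $w$ is replaced by a close smooth approximation with the same mean. Since $d(\Phi_tw,\Phi_Tw)=0$, we get $d(\Phi_tu,u)\le2\varepsilon$. This proves \eqref{back} for almost every mean. The general case follows by adding small constants to $u$ and using the continuity of $d$ and $\Phi_t$.

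It follows that $I=d(u_0,\cdot)$ is a Lipschitz integral on $L^2$. By Theorem \ref{main}, $d(u_0,u_1)=d(u_0,u_0)=0$.
\end{proof}

We can now compare the stability properties of periodic waves in different norms. The relevant notion is an orbital version of Vrko\v{c}'s integral stability \cite{V}.

\begin{df}
A traveling wave with profile $\varphi$ is stable under forcing in a space $Z$ if for each $\varepsilon>0$ there is $\delta>0$ with the following property: every smooth solution of \eqref{forced} on an interval $[0,T]$ with
\[
\|u(0)-\varphi\|_Z+\int_0^T\|r\|_Z\,dt<\delta
\]
satisfies $\inf_\xi\|u(T)-\varphi(\cdot+\xi)\|_Z<\varepsilon$.
\end{df}

A wave that satisfies the criterion of \cite{J} is stable under forcing in $H^1$. Indeed, while the solution remains near the orbit, $\cM$, $\cP$ and $\mathcal{E}$ change by $O(\int\|r\|_{H^1}dt)$, and the coercivity estimate of \cite{J} applies. For $f=u^4$ this covers the long waves and the small amplitude waves treated there. In $L^2$ the answer depends on the nonlinearity.

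\begin{corr}\label{waves}
Let $\varphi$ be the profile of a non-constant traveling wave on $\T$.
\begin{enumerate}
\item[(i)] If $f$ is as in Theorem \ref{steer}, the wave is not stable under forcing in $L^2$.
\item[(ii)] If $f(u)=u^2$, the wave is stable under forcing in $L^2$.
\end{enumerate}
\end{corr}

\begin{proof}
For (i), apply Theorem \ref{steer} with $u_0=\varphi$ and any $u_1$ on the same level set that is not a translate of $\varphi$.

Part (ii) follows from the spectral theory of Hill's equation, in the spirit of \cite{McK}. The periodic and antiperiodic eigenvalues of $-\partial_x^2-u/3$ are conserved. Each of them is Lipschitz and weakly continuous on bounded subsets of $L^2$. Take a sequence of forced solutions with $\delta\to0$. The norms of their final states tend to $\|\varphi\|$, and by \eqref{defect} their eigenvalues tend to those of $\varphi$. So every weak limit of the final states is isospectral with $\varphi$. A cnoidal wave is a one-gap potential, and its isospectral set consists of its translates \cite{MvM}. Since the norms converge, the convergence is strong.
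\end{proof}

\section{Concluding Remarks}

We have shown that, at the level of $L^2$, a polynomial gKdV equation has Lipschitz integrals other than mass and momentum only if it is one of the integrable ones. For the quartic and defocusing equations, the stability of a periodic wave therefore depends essentially on a bound for the energy of the disturbance.

Several questions remain open. The most important is whether the force can be dispensed with, that is, whether the unforced flow is topologically transitive in $L^2$ on the level sets of mass and momentum. Our argument would give this only if its approximate solutions could be shadowed by exact ones, and we have no stability estimates for them. We also obtain no bound on the time $T$ in Theorem \ref{steer}.

Next, the special form of $f$ in Theorem \ref{steer} is used only to prove \eqref{back}. For supercritical focusing nonlinearities there is no finite Gibbs measure, and we obtain only Corollary \ref{chain}. Finally, we send the frequency of the packets to infinity at fixed amplitude, so they are not small in $H^s$ for any $s>0$. Stability under forcing thus holds at $s=1$ and fails at $s=0$ for the energy-stable waves of the quartic equation, and we do not know where the transition lies.

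\end{document}
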